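\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\scr}{\mathscr}
\newcommand{\mf}{\mathfrak}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\dX}{\partial X}
\newcommand{\Hm}{\scr{H}(m)}
\newcommand{\Hnu}{\scr{H}_\Ga(\nu)}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\se}{\mathsf{e}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{eg}{Example}

\title{A reproducing kernel approach to the singularity conjecture\\ for quaternionic and octonionic lattices}
\author{Claude}
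\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the hitting measure of a finitely supported, non-degenerate random walk on a cocompact lattice in $\mathrm{Sp}(n,1)$, $n \geq 2$, or in $F_{4(-20)}$, is singular with respect to Lebesgue measure. This is the remaining case of the singularity conjecture of Kaimanovich and Le Prince for the rank one simple Lie groups with Kazhdan's property (T). Non-singularity is first converted into a containment of reproducing kernel Hilbert spaces of Poisson transforms, and this containment is then excluded by an index argument.
\end{abstract}

Let $X$ be a quaternionic hyperbolic space of quaternionic dimension $n \geq 2$, or the octonionic hyperbolic plane, with sectional curvatures in $[-4,-1]$. Its isometry group, $G$, is $\mathrm{Sp}(n,1)/\{\pm 1\}$ or $F_{4(-20)}$. Fix $o \in X$, and let $m$ be the rotation invariant probability measure on the sphere at infinity, $\dX$. A probability measure, $\mu$, on a discrete and Zariski dense subgroup $\Ga < G$ will be called \emph{admissible} if its support is finite and generates $\Ga$ as a semigroup. If $g_1, g_2, \ldots$ are independent with law $\mu$, then $g_1 \cdots g_j o$ converges almost surely to a point of $\dX$. The law of this point is the \emph{hitting measure}, $\nu$, and it is the only probability measure on $\dX$ with
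$$ \nu = \sum_{g \in \Ga} \mu(g) \, g\nu. $$

Furstenberg constructed random walks on lattices, of infinite support, whose hitting measures are absolutely continuous \cite{Furst}. The \emph{singularity conjecture} of Kaimanovich and Le Prince \cite{KLP} asserts that finite support forces $\nu \perp m$. This is false without discreteness \cite{BPS,Bourgain}, and the conjecture is now posed for discrete, Zariski dense subgroups of semisimple Lie groups, see \cite{LTV}. It is known for non-uniform lattices of rank one \cite{GLJ,GT}, and for subgroups of infinite covolume in groups with property (T) \cite{KZ,LTV}. Progress on cocompact lattices is very recent. B\'enard \cite{Benard} and, independently, Kosenko and Tiozzo \cite{KT} settled the Fuchsian case. Bogachev \cite{Bogachev} proved singularity for classes of real hyperbolic lattices which include, by way of the Kahn--Markovic surface subgroups, all cocompact Kleinian groups. The lattices considered here have property (T), and so they have no subgroups of codimension one at all \cite{NR}. As far as we know, the conjecture has been open for every one of them that is cocompact.

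Our criterion for non-singularity resembles results of Bal, Martin and Naderi \cite{BMN}. They attach to each measure on the circle a reproducing kernel Hilbert space (RKHS) of Cauchy transforms, and they show that domination and absolute continuity of measures can be read from containment and intersection of these spaces. We attach to $m$ and $\nu$ two RKHS of Poisson transforms, $\Hm$ and $\Hnu$, and we show that
$$ \nu \not\perp m \quad \Leftrightarrow \quad \Hm \cap \Hnu \neq \{ 0 \} \quad \Leftrightarrow \quad \Hm \subseteq \Hnu. $$
The advantage of the last statement is that the embedding intertwines operators. No smoothness of the Radon--Nikodym derivative is needed in order to move a solution of a linear equation from the smaller space to the larger one. We exhibit an equation which has a non-zero solution in the first space and none in the second.

\subsection*{Outline}

Section \ref{s:back} collects what we need on (i) the geometry of $X$, (ii) random walks and (iii) von Neumann dimension. Section \ref{s:spaces} introduces the two spaces of Poisson transforms, and Section \ref{s:RK} compares them.

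\begin{thm*}[Theorem \ref{contain}]
Let $\mu$ be admissible on a cocompact lattice $\Ga < G$. Its hitting measure fails to be singular if and only if $\Hm$ is boundedly contained in $\Hnu$.
\end{thm*}

The discrete series of $G$ supplies a finite dimensional representation, $V$, and a non-zero functional on $\Hm \otimes V$ whose $\Ga$-translates have square-summable norms (Theorem \ref{DS}, proved in Appendix \ref{app}). In Section \ref{s:sing} we use an operator of index zero to deduce from the containment that $\Hnu \otimes V$ has such a functional as well. This yields a non-zero, square-summable solution of the harmonic equation of $\mu$, twisted by $V^*$. A theorem of Boschheidgen and Jaikin-Zapirain says that there is none, and our main result follows.

\begin{thm*}[Theorem \ref{main}]
The hitting measure of every admissible measure on a cocompact lattice $\Ga < G$ is singular with respect to $m$.
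\end{thm*}

Together with the known cases, this proves the conjecture for admissible measures on all discrete, Zariski dense subgroups of $G$ (Corollary \ref{alldiscrete}). It also shows that Guivarc'h's inequality between entropy, drift and growth is strict on these lattices (Corollary \ref{drop}).

\begin{remark}
Several ingredients have earlier sources. Cauchy transforms of hitting measures were studied by Kosenko \cite{Kosenko}. The invariant measure on pairs of boundary points in Section \ref{s:RK} goes back to Kaimanovich \cite{Kaim}, and Lemma \ref{cusp} is a variant of the super-exponential avoidance estimates of Gou\"ezel \cite{Gouezel}. The index argument is modelled on the cohomology of lattices with coefficients in principal series, as in the work of Bunke and Olbrich \cite{BO}. No result of \cite{Benard,Bogachev,KT} is used.
\end{remark}

\section{Background} \label{s:back}

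From now on $\Ga < G$ is a cocompact lattice and $\mu$ is admissible. The letters $C,c$ denote positive constants that may change from line to line. They may depend on $X, \Ga, \mu$ and on exponents that have been fixed.

\subsection{Geometry of the ball, calculus on the sphere}

Write $|x| := d(o,x)$ and $|g| := |go|$. Let $K$ be the stabilizer of $o$, and $P = MAN$ the stabilizer of a point $\xi_0 \in \dX$, where $a_t = \exp (tH) \in A$ moves $o$ a distance $t$ towards $\xi_0$. The group $M$ is connected. The eigenvalues of $\mathrm{ad} \, H$ on $\mf{n}$ are $1$ and $2$, and its trace there is
$$ Q = 4n+2 \quad \mbox{or} \quad Q = 22. $$
The volume of a ball of radius $R$, and the number of $\ga \in \Ga$ with $\ga o$ in it, are at most $Ce^{QR}$.

We identify $\dX$ with the unit sphere of $T_o X$. Let $\xi_x \in \dX$ be the direction of $x$, chosen arbitrarily if $x=o$. Identifying $x$ with $\tanh (|x|) \xi_x$ makes $X \cup \dX$ a closed Euclidean ball, and we write $\| x-y \|$ and $\dist$ for Euclidean distances. Since the curvature is at most $-1$, this identification multiplies lengths at $x$ by at most $1/\cosh |x|$. Along a geodesic $x(t)$ from $x$ to $y$, the triangle inequality gives $|x(t)| \geq (x|y) + |t-t_0|$ for some $t_0$. Integration yields
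\begin{equation} \| x - y \| \leq 4 e^{-(x|y)}; \qquad (x|y) := \tfrac12 \left( |x| + |y| - d(x,y) \right). \label{euclid} \end{equation}

Define smooth, positive functions on $\dX$ by
$$ p_x (\xi) := \lim_{z \to \xi} e^{|z| - d(x,z)}, \qquad \om_{x,y} := e^{-d(x,y)} \frac{p_x}{p_y}. $$
Then $gm = p_{go}^Q \, m$, $\om_{gx,gy} \circ g = \om_{x,y}$, and $e^{-2d(x,y)} \leq \om_{x,y} \leq 1$. The number $-\frac12 \log \om_{x,y} (\xi)$ is the Gromov product of $y$ and $\xi$ at $x$. Hence, by Gromov hyperbolicity,
\begin{equation} \max ( \om_{x,y}, \om_{x,z} ) \geq c \quad \mbox{whenever $x$ lies on the geodesic $[y,z]$.} \label{opposite} \end{equation}

\begin{lemma} \label{calculus}
Let $g \in G$ and $\om := \om_{o, g^{-1}o}$. With constants independent of $g$,
\begin{itemize}
\item[\emph{(i)}] $|\nabla^j \log \om | \leq C_j \, \om^{-Qj}$ for $j \geq 1$;
\item[\emph{(ii)}] $|\nabla^j ( f \circ g - f(\xi_{go}) )| \leq C_j \| f \|_{C^{j+1}} \, e^{-|g|} \om^{-Q(j+1)}$ for $j \geq 0$ and $f \in C^\infty (\dX)$;
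\item[\emph{(iii)}] $\om (\xi)^Q \leq C \| g^{-1} o - \xi \|$.
\end{itemize}
\end{lemma}
\begin{proof}
Give $E := \Lambda^{\dim \mf{n}} \mf{g}$ a $K$-invariant inner product for which $H$ is symmetric. Let $e_0$ be a unit vector spanning $\Lambda^{\dim \mf{n}} \mf{n}$ and put $e_{k\xi_0} := k e_0$ for $k \in K$. Then $\xi \mapsto \mathbb{R} e_\xi$ is a smooth equivariant embedding of $\dX$ in projective space. The eigenvalue of $H$ on $e_0$ is $Q$, and its other eigenvalues are at most $Q-1$. Put $\tilde g := e^{-Q|g|} g$, acting on $E$. By the Cartan and Iwasawa decompositions,
$$ \| \tilde g \| = 1, \qquad \| \tilde g - \Pi \| \leq e^{-|g|}, \qquad \| \tilde g e_\xi \| = \om (\xi)^Q, $$
where $\Pi$ has norm one and range $\mathbb{R} e_{\xi_{go}}$. The last formula gives (i), and it shows that $\om^Q$ is uniformly Lipschitz. With $y = g^{-1} o$ we have $\om (\xi_y) = e^{-2|y|} \leq \| y - \xi \|$ and $\| \xi - \xi_y \| \leq 2 \| y - \xi \|$, so (iii) follows.

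For (ii), extend $f - f(\xi_{go})$ to an even function $F$ on $E \setminus \{ 0 \}$, homogeneous of degree zero, whose $C^{j+1}$ norm on the unit sphere is at most $C \| f \|_{C^{j+1}}$. Normalize $\| f \|_{C^{j+1}} = 1$. If $\| B \| \leq 1$, the $j$th derivative of $\xi \mapsto F(B e_\xi)$ is at most $C \| B e_\xi \|^{-j}$, and its derivative with respect to $B$ is at most $C \| B e_\xi \|^{-j-1}$. The first bound proves (ii) where $\| \tilde g e_\xi \| \leq 2 e^{-|g|}$. Elsewhere, $\| B e_\xi \| \geq \frac12 \| \tilde g e_\xi \|$ for all $B$ on the segment from $\Pi$ to $\tilde g$. Since $F \circ \Pi = 0$, integrating the second bound over this segment proves (ii).
\end{proof}

The Laplacian of $X$ satisfies $\Delta_x p_x^b = \vartheta_b \, p_x^b$, where $\vartheta_b := b(b-Q)$. The following facts are standard, see \cite[Chapter IV]{Helgason}. For $b > Q/2$, the Green function $\sg_b (x,y)$ of $\vartheta_b - \Delta$ is a positive, locally integrable function of $r = d(x,y)$. It has the form $e^{-br} h_b (e^{-2r})$ with $h_b$ analytic near $0$. For $Q/2 < a < b$,
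\begin{equation} \int_{\dX} p_y^a \, dm \asymp e^{(a-Q)|y|}, \qquad \int_X \sg_b (x,y) \, p_y^a \, dy = \frac{p_x^a}{\vartheta_b - \vartheta_a}. \label{spherical} \end{equation}

\subsection{Random walks}

The walk steps from $v$ to $vg$ with probability $\mu(g)$. Its steps have length at most $L := \max \{ |g| : \mu (g) > 0 \}$, and its hitting measure when started at $v$ is $v\nu$. The \emph{reflected walk} has law $\check\mu (g) := \mu (g^{-1})$ and hitting measure $\check\nu$. Let $\Gr (v,w)$ be the expected number of visits to $w$ of the walk started at $v$.

Let $\mathrm{R}$ be the right regular representation on $\ell^2 (\Ga)$. As $\Ga$ is not amenable, $\sum \mu(g) \mathrm{R}(g)$ has spectral radius less than one \cite{DG}. In particular there is a $\varrho < 1$ with
\begin{equation} \mu^{*j} (g) \leq C \varrho^j; \qquad g \in \Ga, \ j \geq 0. \label{kesten} \end{equation}
The next result is due to Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM} for symmetric $\mu$, and to Gekhtman and Tiozzo \cite[Theorem 4.1]{GT} in general. Here $h_\mu$ is the asymptotic entropy and $\ell_\mu$ is the drift in $X$, and one always has $h_\mu \leq Q \ell_\mu$.

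\begin{thm*}[Comparison of Green and Riemannian metrics]
The following are equivalent: \emph{(i)} $\nu$ and $m$ are equivalent measures, \emph{(ii)} $h_\mu = Q \ell_\mu$, \emph{(iii)} $\Gr (v,w) \asymp e^{-Q d(vo,wo)}$.
\end{thm*}

Both $\nu$ and $m$ are quasi-invariant and ergodic for $\Ga$, so they are either equivalent or mutually singular. Condition (iii) is unchanged when $\mu$ is replaced by $\check\mu$. Therefore
\begin{equation} \nu \not\perp m \quad \Rightarrow \quad \nu \ll m, \quad \check\nu \ll m, \quad \mbox{and} \quad \Gr (v,w) \leq C e^{-Q d(vo,wo)}. \label{green} \end{equation}

\subsection{Von Neumann dimension} \label{ss:vN}

The group $\Ga$ is finitely generated and linear, hence residually finite, hence sofic. For sofic groups, Boschheidgen and Jaikin-Zapirain proved L\"uck's twisting conjecture: twisting a matrix over $\mathbb{C}[\Ga]$ by a representation of dimension $d$ multiplies its von Neumann rank by $d$ \cite{BJ}. We need the case of full rank.

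\begin{thm*}[Twisting theorem]
Let $W$ be a finite dimensional complex representation of $\Ga$, not necessarily unitary. If a finite sum $\sum c_g \mathrm{R}(g)$ is injective on $\ell^2 (\Ga)$, then $\sum c_g \mathrm{R}(g) \otimes W(g)$ is injective on $\ell^2 (\Ga) \otimes W$.
\end{thm*}

Given a separable Hilbert space $\mathcal{E}$, the von Neumann algebra $\mathcal{M} := \mathrm{R}(\Ga)'' \, \overline{\otimes} \, \mathcal{B}(\mathcal{E})$ has a faithful, normal, semi-finite trace. Let $\mathcal{J}$ be the norm-closed ideal generated by the projections of finite trace. It contains $\mathrm{R}(g) \otimes B$ for every compact $B$. If $T \in \mathcal{M}$ is invertible modulo $\mathcal{J}$, then the projections onto $\mathrm{Ker} \, T$ and $\mathrm{Ker} \, T^*$ have finite trace, and the difference of their traces is a locally constant function of $T$ \cite{Breuer}, \cite[Appendix B]{PR}. Applying this to $I - z \scr{L}$, $0 \leq z \leq 1$, gives the following.

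\begin{thm*}[Breuer's Fredholm alternative]
If the image of $\scr{L} \in \mathcal{M}$ in $\mathcal{M} / \mathcal{J}$ has spectral radius less than one, then $I - \scr{L}$ is injective if and only if it has dense range.
\end{thm*}

\section{Spaces of Poisson transforms} \label{s:spaces}

Fix the integer
$$ s := 8Q + 8, $$
and let $W^s$, with norm $\| \cdot \|_s$, be the $L^2$ Sobolev space of order $s$ on $\dX$. It embeds in $C^2 (\dX)$. The \emph{Poisson transform} of a complex measure $\la$ on $\dX$ is the harmonic function $x \mapsto \int p_x^Q \, d\la$. It determines $\la$, and we identify the two. In this way any Hilbert space of measures whose norm dominates total variation is a RKHS on $X$.

\begin{defn}
For a finite positive measure $\la$, let $\scr{H} (\la) := \{ f \la : f \in W^s \}$, with the quotient norm from $W^s$, and let $k^\la$ be its reproducing kernel. Let $\Hnu$ be the space of measures $\sum_{v \in \Ga} f_v \, v\nu$ for which the following norm is finite:
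$$ \| \la \|^2 := \inf \Big\{ \sum_v e^{s|v|} \| f_v \|_s^2 \ : \ \la = \sum_v f_v \, v \nu \Big\}. $$
\end{defn}

These series converge in total variation, since $\sum e^{-s|v|} < \infty$. Thus $\Hnu$ is the image of a weighted space $\ell^2 (\Ga ; W^s)$ under a co-isometry, $S$, and its reproducing kernel is $\sum_v e^{-s|v|} k^{v\nu}$.

Let $\scr{H}$ be either $\Hm$ or $\Hnu$. Each $\ga \in \Ga$ acts boundedly on $\scr{H}$ by push-forward of measures, and multiplication of measures by a smooth function $f$ has norm at most $C \| f \|_{C^s}$. We will need to view these spaces from other base points. Fix a bounded Borel fundamental domain $D \subset X$. Choose $\ga_x \in \Ga$ with $d(x, \ga_x o) \leq C$ for all $x$, so that $\ga_x = \ga$ for almost every $x \in \ga D$. Put
$$ \| \la \|_x := \| \ga_x^{-1} \la \|, \qquad \| f \|_{C^s, go} := \| f \circ g \|_{C^s}. $$
Moving $x$ a bounded distance changes these norms by a bounded factor, and
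\begin{equation} \| f \la \|_x \leq C \| f \|_{C^s,x} \| \la \|_x. \label{module} \end{equation}
If $V$ is a finite dimensional representation of $G$, then $\Ga$ acts diagonally on $\scr{H} \otimes V$. We define $\| \cdot \|_x$ there by the same formula, and we write $\| T \|_x = \| T \circ \ga_x \|$ for the dual norm.

\begin{defn}
A bounded linear functional, $T$, on $\scr{H} \otimes V$ is \emph{square-summable} if $\sum_{\ga \in \Ga} \| T \circ \ga \|^2 < \infty$.
\end{defn}

\begin{thm} \label{DS}
There is a finite dimensional representation, $V$, of $G$ with
\begin{equation} \| V(g) \| \leq e^{(Q/2+1)|g|}; \qquad g \in G, \label{growth} \end{equation}
for which $\Hm \otimes V$ has a non-zero square-summable functional.
\end{thm}

This does not involve the random walk, and we prove it in Appendix \ref{app}. We fix such a $V$ for the rest of the paper.

\section{Non-singularity in the reproducing kernel sense} \label{s:RK}

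\begin{thm} \label{contain}
The following are equivalent:
\begin{itemize}
\item[\emph{(i)}] $\nu$ is not singular with respect to $m$,
\item[\emph{(ii)}] $\Hm \cap \Hnu \neq \{ 0 \}$,
\item[\emph{(iii)}] $\Hm$ is boundedly contained in $\Hnu$.
\end{itemize}
\end{thm}

By Aronszajn's inclusion theorem \cite{Aron}, (iii) says that $k^m \leq C \sum_v e^{-s|v|} k^{v\nu}$ as positive kernels. To prove it, we must expand $m$ in translates of $\nu$ with rapidly decreasing coefficients. We obtain these by stopping the walk on a set whose deep points are hard to enter.

Given a non-empty open set $U \subseteq \dX$ and $0 < \eps \leq 1$, put
$$ \delta (w) := \dist (wo, U), \qquad \Omega := \left\{ w \in \Ga : \delta (w) < \tfrac{\eps}{4} e^{-|w|/4} \right\}. $$
If $\xi_{wo} \in U$ then $\delta (w) \leq 2 e^{-2|w|}$, so every path that converges to a point of $U$ enters $\Omega$. Start the reflected walk $(y_j)$ at $w \in \Omega$, and define
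$$ \tau := \inf \{ j \geq 1 : y_j \in \Omega \}, \qquad \tau' := \inf \{ j : \delta (y_j) \geq \eps/2 \}, \qquad q_w := \mathbb{P} ( \tau' < \tau ). $$

\begin{lemma} \label{cusp}
For each $l > 0$ there is a $C_l$, independent of $U$ and $\eps$, so that $q_w \leq C_l \, \eps^{-4l} e^{-l|w|}$ for all $w \in \Omega$.
\end{lemma}
\begin{proof}
Let $r := |w|$. The claim is trivial if $e^{r/4} < 1/\eps$, so assume that $\eps \geq e^{-r/4}$. By (\ref{euclid}), a step taken from $y$ has Euclidean length at most $Ce^{-|y|}$. By (\ref{kesten}), $\mathbb{E} \, e^{-|y_j|} \leq e^{-R} + C e^{QR} \varrho^j$ for every $R$. Taking $R$ to be a small multiple of $j$, we find a $\theta < 1$, independent of $w$, so that the expected Euclidean length of the path after time $j$ is at most $C \theta^j$.

Put $h := \frac{\eps}{4} e^{-r/4} > \delta (w)$, and let $\tau'' \leq \tau'$ be the first time that $\delta (y_j) \geq 2h$. Suppose that $\tau' < \tau$. For $1 \leq j < \tau''$ we have $y_j \notin \Omega$, so that
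$$ \tfrac{\eps}{4} e^{-|y_j|/4} \leq \delta (y_j) < 2h, \quad \mbox{and hence} \quad |y_j| > r - 3. $$
Each of the first $\tau''$ steps therefore has Euclidean length at most $C_1 e^{-r}$, while together they have length at least $h$. It follows that the path after time $j_0 := \lfloor h e^r / (2C_1) \rfloor$ has length at least $h/2$. By Markov's inequality, $q_w \leq C h^{-1} \theta^{j_0}$. Since $h \geq \frac14 e^{-r/2}$, this is at most $C e^{r/2} \exp (-c e^{r/2}) \leq C_l e^{-lr}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contain}]
Clearly (iii) implies (ii). Every element of $\Hnu$ is absolutely continuous with respect to $\nu$, so (ii) implies (i). Assume (i), so that (\ref{green}) holds.

Let $\mathbf{P}_w$ be the law of a two-sided path $(x_j)_{j \in \mathbb{Z}}$ in $\Ga$ with $x_0 = w$ and with independent increments $x_{j-1}^{-1} x_j$ of law $\mu$. Its past is a reflected walk, independent of its future, and its pair of ends has law $w \check\nu \otimes w \nu$. The measure $\mathbf{P} := \sum_w \mathbf{P}_w$ is invariant under $\Ga$ and under the time shift, $\Sigma$.

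Given a Borel set $E \subseteq \dX \times \dX$, call a Borel set $Z$ of paths with ends in $E$ a \emph{section over} $E$ if almost every path with ends in $E$ has exactly one shift in $Z$. For instance, one may require $0$ to be the first time at which $|x_j|$ is minimal. Two sections have the same measure, because
$$ \mathbf{P} (Z) = \sum_j \mathbf{P} (Z \cap \Sigma^{-j} Z') = \sum_j \mathbf{P} (\Sigma^j Z \cap Z') = \mathbf{P} (Z'). $$
Denote this value by $J(E)$. Then $J$ is a non-zero $\Ga$-invariant measure. By (\ref{green}) it is a countable sum of finite measures that are absolutely continuous with respect to $m \otimes m$.

The complement of the diagonal is the homogeneous space $G/MA$. It carries a $G$-invariant measure $\Theta \cdot (m \otimes m)$ with $\Theta$ smooth and positive, and $\Ga$ acts ergodically on it by Moore's theorem \cite[Chapter 2]{Zimmer}. Consequently $J = c_0 \Theta \cdot (m \otimes m)$ for a constant $c_0 \in (0, \infty]$.

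Now take non-empty open sets $U, U' \subseteq \dX$ at distance at least $\eps$ from each other, and form $\Omega$ as above. A path with ends in $U' \times U$ has a first visit to $\Omega$. Requiring this visit to occur at time $0$ defines a section. Hence, for Borel sets $E \subseteq U$,
$$ c_0 \int_E \varphi \, dm = J (U' \times E) = \sum_{w \in \Omega} \alpha_w \, w\nu (E); \qquad \varphi (\eta) := \int_{U'} \Theta (\xi, \eta) \, m (d\xi). $$
Here $\alpha_w$ is the probability that the reflected walk from $w$ never returns to $\Omega$ and converges to a point of $U'$, so that $\alpha_w \leq q_w$. By Lemma \ref{cusp} the sum is finite, whence $c_0 < \infty$, and moreover $\sum e^{s|w|} \alpha_w^2 < \infty$. The function $\varphi$ is smooth and positive on $U$. For a fixed $\chi \in C_c^\infty (U)$ and any $f \in W^s$, we obtain
$$ \chi f \, m = \sum_{w \in \Omega} \frac{\alpha_w \chi f}{c_0 \varphi} \, w \nu, \qquad \| \chi f \, m \|_{\Hnu} \leq C \| f \|_s. $$
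A finite partition of unity now gives (iii).
\end{proof}

The same stopping argument shows that $v \nu$ is small in $\Hnu$ away from the direction of $vo$. Here and below, $\chi \in C_c^\infty (-1,1)$ is a fixed function with $\sum_{t \in \mathbb{Z}} \chi ( \cdot + t) = 1$.

\begin{prop} \label{tails}
Suppose that $\nu \not\perp m$. There are exponents $l_0$ and $b_0$ for which the following estimates hold in $\Hnu$.
\begin{itemize}
\item[\emph{(i)}] If $f \in W^s$ vanishes outside an open set $U$ with $\dist (vo, U) \geq \eps$, $0 < \eps \leq 1$, then
$$ \| f \, v\nu \| \leq C \eps^{-l_0} e^{-Q|v|} \| f \|_s. $$
\item[\emph{(ii)}] For all $x \in X$ and $v \in \Ga$, $\| \om_{x,vo}^{b_0} \, v \nu \|_x \leq C e^{-Q d(x,vo)}$.
\item[\emph{(iii)}] If $b \geq b_0 + Q(s+1)$, then for all $y \in X$ and smooth $f$,
$$ \| p_y^b f \nu \|_y \leq C e^{(b-Q)|y|} \left( | f(\xi_y) | + e^{-|y|} \| f \|_{C^{s+1}} \right). $$
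\end{itemize}
\end{prop}
\begin{proof}
(i) Let $a_w$ be the probability that the walk from $v$ first enters $\Omega$ at $w$. By the strong Markov property, $f \, v\nu = \sum_{w \in \Omega} a_w f \, w \nu$. Reversing paths, $a_w$ is the expected number of visits to $v$ before time $\tau$ of the reflected walk from $w$. No such visit precedes $\tau'$, so
$$ a_w \leq \mathbb{E} \left[ 1_{\{ \tau' < \tau \}} \Gr (v, y_{\tau'}) \right]. $$
We have $\| y_{\tau'-1} o - vo \| \geq \eps/2$. By (\ref{euclid}), this gives $d(vo, y_{\tau'} o) \geq |v| + 2 \log (\eps/8) - L$. Thus $a_w \leq C \eps^{-2Q} e^{-Q|v|} q_w$, by (\ref{green}). Lemma \ref{cusp} with $l = s$ proves (i), with $l_0 = 4s + 2Q$.

(ii) First let $x = o$ and $\om := \om_{o,vo}$. Write $\om^{b_0} = \sum_{t \geq 0} f_t$, where $f_t := \chi (t + \frac12 \log \om) \, \om^{b_0}$. By Lemma \ref{calculus}, $\| f_t \|_{C^s} \leq C e^{-2t (b_0 - Qs)}$, and $f_t$ vanishes outside an open set at distance at least $c e^{-2Qt}$ from $vo$. With $b_0 := Q(s + l_0) + 1$, the bounds from (i) have sum at most $C e^{-Q|v|}$. Translation gives the claim for $x \in \Ga o$. The general case follows from (\ref{module}), since $\om_{x,vo} / \om_{x',vo}$ and its powers have bounded $\| \cdot \|_{C^s,x}$ norm when $d(x,x') \leq C$.

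(iii) We have $p_y^b f \nu = e^{b|y|} (\om_{y,o}^{b-b_0} f) \, \om_{y,o}^{b_0} \nu$. If $y = go$, then $\om_{y,o} \circ g = \om_{o,g^{-1}o}$, so Lemma \ref{calculus} gives
$$ \| \om_{y,o}^{b-b_0} f \|_{C^s,y} \leq C \left( |f(\xi_y)| + e^{-|y|} \| f \|_{C^{s+1}} \right). $$
Now apply (\ref{module}) and (ii).
\end{proof}

\section{Singularity via reproducing kernels} \label{s:sing}

\begin{thm} \label{main}
Let $\Ga < G$ be a cocompact lattice and let $\mu$ be an admissible measure on $\Ga$. Then $\nu \perp m$.
\end{thm}

We argue by contradiction. \emph{Until the proof is complete, we assume that $\nu \not\perp m$.} The functional of Theorem \ref{DS} need not extend to $\Hnu$, since an embedding carries vectors forward and functionals backward. We therefore use the Fredholm alternative to trade the functional for a vector, and then to trade back.

\subsection{A transfer operator of index zero}

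Put $l_1 := Qs(s+1)$ and fix $b := b_0 + l_1 + Q(s+1) + 2s$. By Lemma \ref{calculus}, $\| p_y^b \|_{C^s}$ grows at most exponentially in $|y|$. We may therefore fix $b' > b$ so large that
\begin{equation} \int_X \kappa (o,y) \left( e^{(b+s)|y|} + \| p_y^b \|_{C^s} \right) dy < \infty; \qquad \kappa := (\vartheta_{b'} - \vartheta_b) \, \sg_{b'}. \label{kappa} \end{equation}
For $\scr{H} = \Hm$ or $\Hnu$, let $L^2 (\scr{H})$ be the Hilbert space of measurable maps $\Phi : X \to \scr{H} \otimes V$ with $\int \| \Phi (x) \|_x^2 \, dx < \infty$. The \emph{transfer operator} is
$$ (\scr{L} \Phi) (y) := \int_X \kappa (x,y) \left( \frac{p_y}{p_x} \right)^b \Phi (x) \, dx. $$
It commutes with the action $(\ga \Phi)(x) = \ga \Phi (\ga^{-1} x)$ of $\Ga$, and it is given by the same formula on both spaces.

\begin{thm} \label{index}
For $\scr{H} = \Hm$ and for $\scr{H} = \Hnu$, the operator $\scr{L}$ is bounded on $L^2 (\scr{H})$, and $I - \scr{L}$ is injective if and only if it has dense range.
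\end{thm}

\begin{lemma} \label{essential}
On either space, the operators $Z_\ga \la := \om_{o,\ga^{-1}o}^b \, \ga^{-1} \la$, $\ga \in \Ga$, obey
$$ \| Z_\ga \| \leq C e^{(Q/2 + s/2)|\ga|}, \qquad \| Z_\ga \|_{\ess} \leq C e^{(Q/2 - s/4)|\ga|}, $$
where $\| \cdot \|_{\ess}$ is the distance to the compact operators.
\end{lemma}
\begin{proof}
Put $r := |\ga|$ and $\om := \om_{o,\ga^{-1}o}$. Suppose that a smooth function $h$ and a number $\eta$ satisfy $|\nabla^j h| \leq \eta \, \om^{l_1}$ for $0 \leq j \leq s$, and let $B_h f := h \cdot (f \circ \ga)$. By Lemma \ref{calculus}(ii), applied to coordinate functions, the derivatives of $\ga$ of orders $1$ to $s$ are at most $C e^{-r} \om^{-Q(s+1)}$. In the chain rule, a derivative of $f$ of order $i$ is multiplied by $i$ of these. Composition with $\ga$ has norm at most $e^{Qr/2}$ on $L^2 (m)$, and so
$$ \| B_h f \|_s \leq C \eta \, e^{Qr/2} \left( e^{-sr} \| f \|_s + \| f \|_{s-1} \right). $$
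Since $W^s$ embeds compactly in $W^{s-1}$, it follows that on $W^s$,
\begin{equation} \| B_h \| \leq C \eta \, e^{Qr/2}, \qquad \| B_h \|_{\ess} \leq C \eta \, e^{(Q/2 - s)r}. \label{compose} \end{equation}
By Lemma \ref{calculus}(i) and the choice of $b$, this applies with $\eta = C$ to $h = \om^b$ and to $h = \om^{b-Q}$. As $Z_\ga (fm) = e^{-Qr} (B_{\om^{b-Q}} f) \, m$, the lemma holds for $\Hm$.

For $\Hnu$ we have $Z_\ga = Z_\ga S S^*$, so it is enough to estimate
$$ Z_\ga S (f_v) = \sum_v (B_{\om^b} f_v) \, \ga^{-1} v \nu. $$
The relabelling $v \mapsto \ga^{-1} v$ has norm at most $e^{sr/2}$ on the weighted space $\ell^2 (\Ga ; W^s)$, which gives the bound on $\| Z_\ga \|$. For the essential norm, take $R > r$ and divide the indices $v$ into three classes.

The first class is the finite set $|v| < R$. By (\ref{compose}), it contributes an operator of essential norm at most $C e^{(Q/2 - s/2) r}$.

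The second class consists of those remaining $v$ with $|\ga^{-1} v| \leq |v| - r/2$. Here the relabelling has norm at most $e^{-sr/4}$, so the contribution has norm at most $C e^{(Q/2 - s/4) r}$.

For $v$ in the third class, put $u := \ga^{-1} v$. The triangle inequality along the ray through $uo$ gives $p_{\ga^{-1} o} (\xi_{uo}) \geq e^{|u| - |v|} > e^{-r/2}$, that is, $\om (\xi_{uo}) < e^{-r/2}$. Let $\psi := \psi_0 (e^{r/2} \om)$, where $\psi_0$ is a fixed smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and split $\om^b = \psi \om^b + (1-\psi) \om^b$. The estimate (\ref{compose}) applies to $\psi \om^b$ with $\eta = C e^{-sr}$, so this part contributes at most $C e^{(Q/2 - s/2) r}$ to the norm. The other part vanishes outside $\{ \om > 2 e^{-r/2} \}$, and the distance from $uo$ to this set has a positive lower bound depending only on $\ga$. By Proposition \ref{tails}(i), its contribution to $Z_\ga S (f_v)$ has norm at most
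$$ C(\ga) \sum_{|v| \geq R} \| f_v \|_s \leq C(\ga) \Big( \sum_{|v| \geq R} e^{-s|v|} \Big)^{1/2} \| (f_v) \|. $$
Letting $R \to \infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
Up to an equivalent norm, identify $L^2 (\scr{H})$ with $\ell^2 (\Ga) \otimes L^2 (D) \otimes \scr{H} \otimes V$ by sending $\Phi$ to the function $(g,x) \mapsto p_x^{-b} g^{-1} \Phi (gx)$. The power $\scr{L}^j$ has the same form as $\scr{L}$, with $\kappa$ replaced by its $j$-fold convolution, $\kappa_j$. Since $p_{\ga y} \circ \ga = e^{|\ga|} \om_{o, \ga^{-1}o} \, p_y$, we find that
\begin{equation} \scr{L}^j = \sum_{\ga \in \Ga} \mathrm{R} (\ga^{-1}) \otimes \kappa_{j,\ga} \otimes Y_\ga; \qquad Y_\ga := e^{b|\ga|} Z_\ga \otimes V(\ga^{-1}). \label{series} \end{equation}
Here $\kappa_{j,\ga}$ is the integral operator on $L^2 (D)$ with kernel $\kappa_j (x, \ga y)$. It is compact, since truncating the integrable radial kernel $\kappa_j$ approximates it in norm by Hilbert--Schmidt operators.

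By Lemma \ref{essential}, (\ref{growth}) and the choice of $s$, we have $\| Y_\ga \| \leq C e^{(b+s)|\ga|}$, and
$$ Y_\ga = Y'_\ga + Y''_\ga, \qquad Y'_\ga \mbox{ compact}, \qquad \| Y''_\ga \| \leq C e^{(b-1-Q)|\ga|}. $$
By (\ref{kappa}) and the triangle inequality, $\kappa_j (o,y) e^{(b+s)|y|}$ is integrable. The Schur test now shows that (\ref{series}) converges in norm, so $\scr{L}$ belongs to the algebra $\mathcal{M}$ of Subsection \ref{ss:vN}. The series formed with $Y'_\ga$ also converges in norm, and its sum lies in $\mathcal{J}$. By the Schur test and (\ref{spherical}), the series formed with $Y''_\ga$ has norm at most
$$ C \int_X \kappa_j (o,y) e^{(b-1-Q)|y|} \, dy \leq C \int_{\dX} \int_X \kappa_j (o,y) \, p_y^{b-1} \, dy \, dm = C \left( \frac{\vartheta_{b'} - \vartheta_b}{\vartheta_{b'} - \vartheta_{b-1}} \right)^j, $$
with $C$ independent of $j$. The last ratio is less than one, so Breuer's Fredholm alternative applies.
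\end{proof}

\subsection{Square-summable functionals and twisted harmonic functions}

\begin{lemma} \label{notdense}
The range of $I - \scr{L}$ is not dense in $L^2 (\Hm)$.
\end{lemma}
\begin{proof}
Let $T$ be the functional of Theorem \ref{DS}. Since $\int \| T \|_x^2 \, dx < \infty$, the formula $\Phi \mapsto \int T (\Phi (x)) \, dx$ defines a non-zero bounded functional on $L^2 (\Hm)$. By (\ref{spherical}), $\int \kappa (x,y) (p_y / p_x)^b \, dy = 1$, and by (\ref{kappa}) this integral converges absolutely in $C^s (\dX)$, locally uniformly in $x$. Hence the functional annihilates $(I - \scr{L}) \Phi$ for compactly supported $\Phi$, and so for all $\Phi$.
\end{proof}

On $\Hnu$ we need the converse implication.

\begin{prop} \label{constant}
If the range of $I - \scr{L}$ is not dense in $L^2 (\Hnu)$, then $\Hnu \otimes V$ has a non-zero square-summable functional.
\end{prop}
\begin{proof}
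A non-zero functional that annihilates the range has the form $\Phi \mapsto \int T_x (\Phi (x)) \, dx$, where the $T_x$ are functionals on $\Hnu \otimes V$ and $\int \| T_x \|_x^2 \, dx < \infty$. It suffices to show that $T_x$ does not depend on $x$.

Put $F_x (\la) := T_x (p_x^b \la)$ for $\la \in \Hnu \otimes V$. Given $\varphi \in C_c^\infty (X)$, the operator $I - \scr{L}$ sends $((\vartheta_{b'} - \Delta) \varphi)(x) \, p_x^b \la$ to $((\vartheta_b - \Delta) \varphi)(x) \, p_x^b \la$. Thus $(\vartheta_b - \Delta) F = 0$ in the sense of distributions. After a change on a null set, $F_x$ and $T_x$ are smooth in $x$.

Fix $x \in X$ and take $R > |x| + 1$. Let $\zeta (y) := \zeta_0 (|y| - R)$, where $\zeta_0$ is a fixed smooth function equal to $1$ on $(-\infty, 0]$ and to $0$ on $[1, \infty)$. Pairing $F$ with $(\vartheta_b - \Delta) (\zeta \, \sg_b (x, \cdot))$ gives
\begin{equation} F_x = \int_{R \leq |y| \leq R+1} E_R (x,y) F_y \, dy; \qquad E_R (x, \cdot) := \sg_b (x, \cdot) \Delta \zeta + 2 \nabla \zeta \cdot \nabla \sg_b (x, \cdot). \label{shell} \end{equation}
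In what follows, constants may depend on $x$. By comparison with curvature $-1$, the segment $[o,x]$ subtends an angle $O(e^{-|y|})$ at $y$. The radial derivative of $d(x,y)$ in $y$ is therefore $1 + O(e^{-|y|})$, and integration gives $d(x,y) = |y| - \log p_x (\xi_y) + O(e^{-|y|})$. The functions $\Delta \zeta$ and $\nabla \zeta$ are bounded, and $\nabla \zeta$ is radial. From the form of $\sg_b$ we conclude that
$$ E_R (x,y) = O(e^{-bR}), \qquad E_R (x,y) = p_x (\xi_y)^b E_R (o,y) + O(e^{-(b+1)R}). $$

Fix a smooth $f$ and $\se \in V$. Applying (\ref{shell}) at $x$ and at $o$, we obtain
$$ (T_x - T_o) (f \nu \otimes \se) = \int_{R \leq |y| \leq R+1} T_y ( p_y^b f_y \nu \otimes \se ) \, dy; \qquad f_y := \left( E_R (x,y) p_x^{-b} - E_R (o,y) \right) f. $$
Here $|f_y (\xi_y)| \leq C e^{-(b+1)R}$ and $\| f_y \|_{C^{s+1}} \leq C e^{-bR}$. By Proposition \ref{tails}(iii) and (\ref{growth}),
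$$ \| p_y^b f_y \nu \otimes \se \|_y \leq C e^{-(Q+1)R} e^{(Q/2+1)R} = C e^{-QR/2}. $$
The shell has volume at most $Ce^{QR}$, so by the Cauchy--Schwarz inequality,
$$ | (T_x - T_o) (f \nu \otimes \se) |^2 \leq C \int_{|y| \geq R} \| T_y \|_y^2 \, dy. $$
The right side tends to $0$ as $R \to \infty$. Hence $T_x (f \nu \otimes \se)$ is independent of $x$. Since $\scr{L}$ commutes with $\Ga$, the same reasoning applies to the family $T_{vx} \circ v$, for each $v \in \Ga$. The vectors $v (f \nu \otimes \se)$ have dense span in $\Hnu \otimes V$, and the claim follows.
\end{proof}

\begin{prop} \label{vanish}
Every square-summable functional on $\Hnu \otimes V$ is zero.
\end{prop}
\begin{proof}
Let $T$ be square-summable, and define $u \in \ell^2 (\Ga) \otimes V^*$ by $u(v)(\se) := T (v\nu \otimes v \se)$. The identity $\nu = \sum \mu (g) g \nu$ says that
$$ u = \sum_g \mu (g) \left( \mathrm{R}(g) \otimes V^* (g) \right) u. $$
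The operator $I - \sum \mu (g) \mathrm{R} (g)$ is invertible and $\mu$ has finite support. By the twisting theorem, $u = 0$. That is,
\begin{equation} T (v \nu \otimes \se) = 0; \qquad v \in \Ga, \ \se \in V. \label{killed} \end{equation}

It remains to insert smooth coefficients. Fix a smooth $f$ and $\se \in V$. Stopping the walk when it first reaches distance at least $R$ from $o$ gives $\nu = \sum c_v \, v \nu$, where the sum is over $R \leq |v| \leq R + L$, and $c_v \leq C e^{-QR}$ by (\ref{green}). By (\ref{killed}),
\begin{equation} T (f \nu \otimes \se) = \sum_v c_v \, T \big( (f - f(\xi_{vo})) \, v \nu \otimes \se \big). \label{stopped} \end{equation}
We cut each term into pieces along the geodesic $[o,vo]$. For integers $0 \leq t < |v| + 1$, let $x_t = x_t (v)$ be the point of this geodesic at distance $t' := \min (t, |v|)$ from $o$, and put
$$ \chi_t := \chi \left( t + \tfrac12 \log \om_{o,vo} \right) = \chi \left( t - t' + \tfrac12 \log \frac{\om_{x_t, vo}}{\om_{x_t, o}} \right). $$
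These functions sum to $1$. On the support of $\chi_t$, the functions $\om_{x_t, vo}$ and $\om_{x_t,o}$ are comparable, so both are bounded below by (\ref{opposite}). For $t \geq 1$ we have $\xi_{x_t} = \xi_{vo}$, and Lemma \ref{calculus} gives
$$ \big\| \chi_t \, (f - f(\xi_{vo})) \, \om_{x_t, vo}^{-b_0} \big\|_{C^s, x_t} \leq C e^{-t}. $$
For $t=0$ this follows from part (i) of that lemma alone. Together with (\ref{module}), Proposition \ref{tails}(ii) and (\ref{growth}), this yields
$$ \big\| \chi_t \, (f - f(\xi_{vo})) \, v \nu \otimes \se \big\|_{x_t} \leq C e^{Qt/2} e^{-Q(R-t)}. $$
If $\ga_{x_t (v)}$ equals a given $\ga$, then $| t - |\ga| | \leq C$ and $d(\ga o, vo) \leq R - |\ga| + C$. There are at most $C e^{Q(R - |\ga|)}$ such pairs $(v,t)$. Substituting in (\ref{stopped}),
$$ | T (f \nu \otimes \se) | \leq C \sum_{|\ga| \leq R + C} e^{Q|\ga|/2 - QR} \, \| T \circ \ga \|. $$
As $R \to \infty$, the sequences $\ga \mapsto e^{Q|\ga|/2 - QR} \, 1_{\{ |\ga| \leq R + C \}}$ stay bounded in $\ell^2 (\Ga)$ and tend to $0$ pointwise, hence weakly. Therefore $T (f \nu \otimes \se) = 0$. Each $T \circ v$ is also square-summable, so $T$ vanishes on a dense subspace.
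\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\nu \not\perp m$. By Lemma \ref{notdense} and Theorem \ref{index}, there is a non-zero $\Phi \in L^2 (\Hm)$ with $\scr{L} \Phi = \Phi$. By Theorem \ref{contain}, $\Hm$ embeds boundedly in $\Hnu$. The embedding is the identity on measures, so it is injective and it commutes with $\Ga$ and with multiplication by smooth functions. Thus $\Phi$ is also a non-zero fixed vector of $\scr{L}$ in $L^2 (\Hnu)$. By Theorem \ref{index} again, the range of $I - \scr{L}$ is not dense in $L^2 (\Hnu)$. Proposition \ref{constant} now contradicts Proposition \ref{vanish}.
\end{proof}

\begin{remark}
The exponent $Q/2+1$ in (\ref{growth}) is the largest that the proofs of Propositions \ref{constant} and \ref{vanish} allow. Both gain exactly one power of $e^{-R}$ from the Lipschitz continuity of a coefficient, and both conclude from the vanishing of the tails of a convergent sum or integral. Appendix \ref{app} attains this exponent by using a discrete series representation whose parameter is adjacent to a wall.
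\end{remark}

\begin{cor} \label{alldiscrete}
The hitting measure of an admissible measure on any discrete, Zariski dense subgroup of $G$ is singular with respect to $m$.
\end{cor}
\begin{proof}
Since $G$ has property (T), the case of infinite covolume is the theorem of Kim and Zimmer \cite{KZ}, obtained independently in \cite{LTV} for symmetric measures. Non-uniform lattices are geometrically finite and not convex cocompact, so they are covered by \cite[Corollary 4.2]{GT}. Theorem \ref{main} covers the remaining case.
\end{proof}

\begin{cor} \label{drop}
For every admissible measure on a cocompact lattice in $G$, $h_\mu < Q \ell_\mu$. In the visual metric $e^{-(\xi | \eta)}$, the Hausdorff dimension of $\nu$ is strictly less than $Q$, the dimension of $\dX$.
\end{cor}
\begin{proof}
The first claim follows from Theorem \ref{main} and the comparison theorem of Section \ref{s:back}. The dimension of $\nu$ is $h_\mu / \ell_\mu$ by \cite{Tanaka}.
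\end{proof}

\appendix

\section{Square-summable functionals from the discrete series} \label{app}

In this appendix we may replace $G$ by $\mathrm{Sp}(n,1)$ in the quaternionic case, since the representation that we construct will be trivial on the centre. For an irreducible representation $\sigma$ of $M$ and $z \in \mathbb{R}$, the principal series $I(\sigma, z)$ consists of the smooth functions on $G$, with values in the space of $\sigma$, that satisfy
$$ F (g u a_t n) = e^{-(Q/2 + z) t} \sigma (u)^{-1} F(g); \qquad u \in M, \ n \in N. $$
The group acts by left translation. Use the Cartan subalgebra $\mathbb{R} H \oplus \mf{t}$ with $\mf{t} \subseteq \mf{m}$, and choose positive roots that include those of $\mf{n}$. Let $\rho$ and $\rho_{\mf{m}}$ be the half sums of the positive roots of $\mf{g}$ and $\mf{m}$. The infinitesimal character, $\Lambda$, of $I(\sigma,z)$ has $\Lambda (H) = z$, and its restriction to $\mf{t}$ is the highest weight of $\sigma$ plus $\rho_{\mf{m}}$. As $H$ is the coroot of the real root, $\Lambda$ is singular when $z=0$.

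Write elements of the opposite group $\bar N$ as $\bar n = \exp (Z_1 + Z_2)$, with $[H, Z_i] = -i Z_i$ for $i=1,2$. Put
$$ \langle \bar n \rangle := \| Z_1 \| + \| Z_2 \|^{1/2}, \qquad \delta_t \bar n := a_t \bar n a_{-t}. $$
Then $\bar n \mapsto Z_1 (\bar n)$ is a homomorphism, $\langle \delta_t \bar n \rangle = e^{-t} \langle \bar n \rangle$, and $\delta_t$ has Jacobian $e^{-Qt}$. If $\bar n \in K a_{h(\bar n)} N$, then $e^{h(\bar n)} \asymp (1 + \langle \bar n \rangle)^2$, and $m$ is the image of $e^{-Q h(\bar n)} d \bar n$ under $\bar n \mapsto \bar n \xi_0$.

We use two classical theorems. The first is a consequence of \cite{KW}, and all such embeddings in real rank one are listed in \cite{BS}. For the second, see \cite[Chapter VII]{Knapp}.

\begin{thm*}[Knapp--Wallach]
Let $\pi$ be a discrete series representation of $G$ with Harish-Chandra parameter $\Lambda_0$, and let $\alpha$ be a non-compact root that is simple in the positive system defined by $\Lambda_0$. Then $\pi$ is a constituent of $I(\sigma, \langle \Lambda_0, \alpha^\vee \rangle)$ for some $\sigma$.
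\end{thm*}

\begin{thm*}[Langlands]
For $z > 0$, let $\mathcal{A} F(g) := \int_{\bar N} F (g \bar n) \, d \bar n$. The quotient of the $K$-finite vectors of $I(\sigma,z)$ by the kernel of $\mathcal{A}$ is irreducible and not tempered.
\end{thm*}

\begin{lemma} \label{moments}
There are a $\sigma$, for which $I(\sigma,1)$ has infinitesimal character conjugate to $\rho$, and a non-zero $F \in I(\sigma,1)$, so that for all $k \in K$,
\begin{equation} \int_{\bar N} F (k \bar n) \, d \bar n = 0, \qquad \int_{\bar N} F (k \bar n) \otimes Z_1 (\bar n) \, d \bar n = 0. \label{twomoments} \end{equation}
\end{lemma}
\begin{proof}
The group $G$ has a compact Cartan subgroup. Choose positive roots for it and let $\Lambda_0$ be their half sum. Some simple root $\alpha$ is non-compact, and $\langle \Lambda_0, \alpha^\vee \rangle = 1$. Hence some $I(\sigma,1)$ with infinitesimal character conjugate to $\rho$ has a discrete series constituent. By Langlands' theorem, it contains an $F \neq 0$ with $\mathcal{A} F = 0$.

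Every element of $I(\sigma,1)$ satisfies
\begin{equation} \| F (k \bar n) \| \leq C (1 + \langle \bar n \rangle)^{-Q-2}, \label{Fdecay} \end{equation}
so $F_1 (g) := \int F(g \bar n) \otimes Z_1 (\bar n) \, d \bar n$ converges, and left derivatives can be taken under the integral. Since $\mathcal{A} F = 0$ and $Z_1$ is a homomorphism, $F_1$ is right $\bar N$-invariant. It is $M$-equivariant, and a change of variables gives
$$ F_1 (g a_t) = e^{-(Q/2+1)t} e^{(Q+1)t} F_1 (g) = e^{Qt/2} F_1 (g). $$
Thus $F_1$ lies in a finite sum of principal series induced from $MA \bar N$ with parameter $z = 0$. Their infinitesimal characters are singular, while that of $F_1$ is regular. Hence $F_1 = 0$.
\end{proof}

\begin{eg}[The quaternionic case]
For $\mathrm{Sp}(n,1)$ one can write $F$ down, without either of the two theorems. Let $\sigma$ be the representation of $\mathrm{Sp}(1)$ of dimension $2n+1$. View it as a representation of $K = \mathrm{Sp}(n) \times \mathrm{Sp}(1)$, and by restriction as an irreducible representation of $M$. In the coordinates used below, $I(\sigma,1)$ has $\Lambda = (n+1, -n, n-1, \ldots, 1)$. Let $F \in I(\sigma,1)$ be given on $K$ by $F(k) = \sigma (k)^{-1} \se$, $\se \neq 0$. In suitably scaled coordinates, $Z_2$ is an imaginary quaternion and
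$$ F (k \bar n) = |w|^{-2n-2} \sigma (w/|w|)^{-1} F(k); \qquad w := 1 + \| Z_1 \|^2 + Z_2. $$
By conjugation invariance, the integral of $|w|^{-2n-2} \sigma (w/|w|)^{-1}$ over $Z_2$ is a scalar. Take the trace and substitute $\| Z_2 \| = (1 + \| Z_1 \|^2) \tan \theta$. The scalar is then a multiple of
$$ \int_0^{\pi/2} \sin ((2n+1) \theta) \, \sin \theta \, \cos^{2n-2} \theta \, d\theta. $$
This is zero, because $\sin \theta \cos^{2n-2} \theta$ is a combination of the functions $\sin (j\theta)$ with $j \leq 2n-1$ odd. Both parts of (\ref{twomoments}) follow.
\end{eg}

\begin{lemma} \label{dominant}
With $\sigma$ as in Lemma \ref{moments}, there is an irreducible finite dimensional representation, $W$, of the adjoint group, in which the largest eigenvalue of $H$ is $Q/2+1$, and $M$ acts on the corresponding eigenspace, $W^+$, by $\sigma$.
\end{lemma}
\begin{proof}
The required highest weight is $\varpi := \Lambda + \rho - 2 \rho_{\mf{m}}$. It belongs to the root lattice, since $\Lambda$ is conjugate to $\rho$, and it is dominant for $\mf{m}$. We must check dominance for the one remaining simple root.

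In type $C_{n+1}$ we have $\rho = (n+1, n, \ldots, 1)$, $2\rho_{\mf{m}} = (1,-1,2n-2, \ldots, 2)$ and $\Lambda (H) = \Lambda_1 + \Lambda_2 = 1$. The remaining simple root is $e_2 - e_3$. As $\Lambda$ is a signed permutation of $\rho$,
$$ \varpi_2 - \varpi_3 = \Lambda_2 - \Lambda_3 + 2n = 2n + 1 - (\Lambda_1 + \Lambda_3) \geq 0. $$

In type $F_4$ we have $\rho = \frac12 (11,5,3,1)$, $2 \rho_{\mf{m}} = (0,5,3,1)$ and $\Lambda (H) = 2 \Lambda_1 = 1$. The remaining simple root is $\frac12 (1,-1,-1,-1)$, and its coroot pairs with $\varpi$ to give the integer $\frac{21}{2} - (\Lambda_2 + \Lambda_3 + \Lambda_4)$. Since $\| \Lambda \|^2 = \| \rho \|^2 = 39$, we have $\Lambda_2 + \Lambda_3 + \Lambda_4 \leq \sqrt{117} < 11$. This integer is therefore non-negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DS}]
Let $V := W^*$, with a $K$-invariant inner product for which $H$ is self-adjoint. Then (\ref{growth}) follows from the Cartan decomposition. Regard the function $F$ of Lemma \ref{moments} as taking values in $W^+$. Since $N$ fixes $W^+$ pointwise, $\tilde F (g \xi_0) := g F(g)$ is a well-defined, non-zero, smooth function from $\dX$ to $W$. Using the pairing of $W$ with $V$, define a non-zero functional on $\Hm \otimes V$ by
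$$ T (\varphi \, m) := \int_{\dX} \langle \tilde F, \varphi \rangle \, dm; \qquad \varphi \in W^s \otimes V. $$
We claim that
\begin{equation} | T ( g (\varphi \, m) ) | \leq C e^{-(Q+1)|g|/2} \| \varphi \|_{C^2}; \qquad g \in G. \label{decay} \end{equation}
This proves the theorem, because $W^s$ embeds in $C^2$ and $\sum_\ga e^{-(Q+1)|\ga|} < \infty$.

The action of $K$ preserves $m$ and the $C^2$ norm, so we may take $g = k a_{-t}$ with $k \in K$ and $t = |g|$. Define a functional on $W^+$ by $\psi (\bar n) := e^{-Q h(\bar n)} \langle \bar n \, \cdot \, , \varphi (\bar n \xi_0) \rangle$. Then
$$ T (g (\varphi \, m)) = \int_{\bar N} \psi (\bar n) \big( F (k a_{-t} \bar n) \big) \, d \bar n = e^{(1 - Q/2) t} \int_{\bar N} \psi (\delta_t \bar n) \big( F (k \bar n) \big) \, d \bar n. $$
The element $\bar n$ multiplies the norms of vectors in $W^+$ by $e^{(Q/2+1) h(\bar n)}$, so $\| \psi (\bar n) \| \leq C \| \varphi \|_{C^0}$. Let $\psi_1$ be the sum of the constant term and the term linear in $Z_1$ in the Taylor expansion of $\psi$ at the identity. Taylor's theorem for $\langle \bar n \rangle \leq 1$, and the boundedness of $\psi$ for $\langle \bar n \rangle \geq 1$, give
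$$ \| \psi (\bar n) - \psi_1 (\bar n) \| \leq C \| \varphi \|_{C^2} \min \left( \langle \bar n \rangle^2, \langle \bar n \rangle \right) \leq C \| \varphi \|_{C^2} \langle \bar n \rangle^{3/2}. $$
By (\ref{twomoments}), $\psi_1$ contributes nothing to the last integral. Hence, by (\ref{Fdecay}),
$$ | T (g (\varphi \, m)) | \leq C e^{(1 - Q/2) t} e^{-3t/2} \| \varphi \|_{C^2} \int_{\bar N} \frac{\langle \bar n \rangle^{3/2}}{(1 + \langle \bar n \rangle)^{Q+2}} \, d \bar n. $$
The integral is finite, since $\{ \langle \bar n \rangle \leq r \}$ has measure $C r^Q$. This proves (\ref{decay}).
\end{proof}

\end{document}
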